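\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}_2}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Hanani--Tutte for atomic and simultaneous\\ embeddings of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fulek and Kyn\v{c}l determined when a map of a graph that is approximable by independently even drawings is approximable by embeddings. We prove such a theorem for two much more general problems: atomic embeddability, which includes clustered planarity and thickenability of 2-complexes, and simultaneous planarity of two graphs with an arbitrary common subgraph. In both, an embedding exists if and only if a linear system over $\Z$ is solvable and its solutions do not force a certain cyclic pattern, which we call a spiral. The criterion refers only to the input and involves no derivatives. It yields a polynomial-time algorithm for simultaneous embedding of two graphs with fixed edges (SEFE), whose complexity was a long-standing open problem.
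\end{abstract}

\section{Introduction}

By the Hanani--Tutte theorem~\cite{Ha,Tu}, a graph is planar as soon as it has a plane drawing in which every two independent edges cross evenly. Its unified version~\cite{PSS,FKP} also preserves the rotation at each vertex whose edges cross one another evenly. Since such drawings are described by linear equations, it is natural to ask for analogous results on constrained planarity.

Fulek and Kyn\v{c}l~\cite{FK}, extending work of M.~Skopenkov~\cite{Sko}, answered this question for a graph that has to be drawn in a prescribed system of discs joined by bands. They showed that an independently even drawing can be turned into a compatible embedding, unless an iterated \emph{derivative} of the instance contains a cycle that winds around too many times. The exception is necessary~\cite{RS,FKMP}. They also considered the generalization in which discs are replaced by spheres with holes, and treated spheres with at most two holes.

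This generalization is now called \emph{atomic embeddability}. It contains clustered planarity and thickenability of 2-complexes. Fulek and T\'oth~\cite{FT}, building on Carmesin~\cite{Ca}, solved it in polynomial time, and Bl\"asius, Fink and Rutter~\cite{BFR} in quadratic time. Their algorithms rewrite the instance step by step. We know of no Hanani--Tutte theorem in this generality.

Beyond these problems lies \emph{simultaneous planarity} of two graphs~\cite{Br}, to which most known planarity variants reduce~\cite{Sch}. Schaefer~\cite{Sch} conjectured that it obeys a Hanani--Tutte theorem without exceptions; this is false~\cite{GMS,FKMP}. Polynomial algorithms are known if the common graph is connected~\cite{FT,BFR} and in several other cases~\cite{BKR}. The general case was still listed as open in October 2026~\cite{De}.

\paragraph{Notation.}
Graphs are finite and loopless. Input graphs are simple, while auxiliary graphs may have multiple edges. Drawings are piecewise linear and in general position. The \emph{rotation} at $v$ is the counterclockwise order of the set $E(v)$ of edges at $v$. A vertex is \emph{even} in a drawing if every two of its edges cross evenly.

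\paragraph{Atomic instance.}
We are given graphs $G,H$ and a map $\varphi:V(G)\to V(H)$ sending adjacent vertices to adjacent or equal ones. Each $\nu\in V(H)$ has an \emph{atom}, an oriented sphere with one hole for each edge at $\nu$. For each edge of $H$ the two corresponding holes are glued along a circle, called a \emph{pipe}. The instance specifies whether this gluing preserves or reverses orientation. We consider only drawings of $G$ in which each $v$ lies in the atom of $\varphi(v)$, an edge between two atoms crosses their common pipe once, and edges meet pipes nowhere else. Such a drawing is an \emph{embedding} if it has no crossings, and a \emph{$\Z$-embedding} if every two independent edges cross evenly.

\paragraph{Simultaneous instance.}
We are given a graph $U=G_1\cup G_2$, where $G_1,G_2$ have the same vertex set. The edges of $G_0=G_1\cap G_2$ are \emph{common}. We draw $U$ on the sphere, and we disregard all crossings between an edge outside $G_1$ and an edge outside $G_2$. With this convention, embeddings, $\Z$-embeddings and even vertices are defined as above.

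\subsection{The result}

A \emph{site} is a pipe of an atomic instance or a vertex of a simultaneous instance. In a $\Z$-embedding $\psi$, the edges at a site have a cyclic order. For two of them, let $k(e,f)\in\Z$ be the parity of their crossings. At a pipe we count only the crossings in one of its two atoms, chosen so as not to contain a common end of $e$ and $f$. If both atoms qualify, they give the same parity. The site is \emph{even} if $k$ vanishes on all pairs. The \emph{orientation} in $\psi$ of a triple $(a,b,c)$ of distinct edges at the site is
\[
o(a,b,c)+k(a,b)+k(b,c)+k(c,a)\in\Z,
\]
where $o(a,b,c)=0$ if $a,b,c$ appear in this cyclic order, and $o(a,b,c)=1$ otherwise.

\begin{definition}
A \emph{spiral} is a nonempty cyclic sequence of triples $(a_i,b_i,c_i)$ of distinct edges at one site such that $(a_{i+1},c_{i+1})\in\{(a_i,b_i),(b_i,c_i)\}$ for all $i$. It is \emph{forced} if in every $\Z$-embedding all its triples have the same orientation, which may depend on the $\Z$-embedding.
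\end{definition}

In a cyclic order the triples of a spiral cannot all have the same orientation, as the arc from $a_i$ through $b_i$ to $c_i$ would shrink at every step. Our main results say that this is the only obstruction that parity misses.

\begin{theorem}\label{thm:atomic}
For an atomic instance that has a $\Z$-embedding, the following are equivalent.
\begin{enumerate}[(a)]
\item The instance has an embedding.
\item Every site is even in some $\Z$-embedding.
\item No spiral is forced.
\end{enumerate}
If they hold, then for every $\Z$-embedding $\psi$ there is an embedding with the same rotation as $\psi$ at all even vertices of $\psi$.
\end{theorem}

\begin{theorem}\label{thm:sim}
The statement of Theorem~\ref{thm:atomic} holds for every simultaneous instance.
\end{theorem}

\begin{theorem}\label{thm:alg}
Whether an atomic or simultaneous instance of size $n$ has an embedding can be decided in $O(n^6)$ time. If it does, the rotation system of an embedding can be found in polynomial time.
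\end{theorem}

Theorem~\ref{thm:sim} is a corrected form of Schaefer's conjecture, and Theorem~\ref{thm:alg} settles the complexity of SEFE for two graphs. For atomic instances, the algorithm of~\cite{BFR} is faster than ours. Simultaneous planarity of three graphs is NP-complete~\cite{Ga}, and so is atomic embeddability with toroidal atoms~\cite{FT}. Hence no efficiently testable criterion covers these extensions unless $\mathrm P=\mathrm{NP}$.

For the setting of~\cite{FK} we obtain a criterion without derivatives. There we regard each band as a part of one of its two discs, so that pipes become arcs. We add to each pipe one auxiliary uncrossed edge, which marks where its cyclic order is cut open.

\begin{corollary}\label{cor:disc}
The statement of Theorem~\ref{thm:atomic} holds for drawings in a thickening of $H$ by discs and bands, orientable or not.
\end{corollary}

The description of the exceptional instances by winding cycles in~\cite{FK} is specific to that setting. We neither use nor reprove it.

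\paragraph{Organization and outline of the proofs.}
In Section~\ref{sec:prelim} we replace drawings by bilinear forms attached to vertices. Section~\ref{sec:red} shows that three operations, adapted from~\cite{Ca,FT,BFR}, act on these forms. They can get stuck in only one way, and this exhibits a spiral of the original instance (Section~\ref{sec:atomic}).

For Theorem~\ref{thm:sim} we cut along a common cycle. The difficulty is that the side on which each bridge of the cycle lies is not determined. We show that any choice of sides permitted by the linear system can be realized, provided that each bridge can be embedded on its own. The main tool is proved in Section~\ref{sec:spine}; it is modelled on the fact that the obstruction in~\cite{FK} lies in a single component of $G$. Section~\ref{sec:sim} completes the proof, and Section~\ref{sec:alg} gives the algorithm.

\section{Preliminaries}\label{sec:prelim}

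Values of forms are taken modulo 2. Sets are identified with vectors over $\Z$, so $a+b=\{a,b\}$ for $a\ne b$.

\subsection{Rotations modulo 2}

Let $\Ev(X)$ be the space of even subsets of a finite set $X$. A \emph{$\Z$-rotation} on $X$ is a bilinear form $\beta$ on $\Ev(X)$ with $\beta(x,x)=|x|/2$. Expanding $\beta(x+y,x+y)$ gives
\begin{equation}\label{eq:polar}
\beta(x,y)+\beta(y,x)=|x\cap y|.
\end{equation}
The \emph{reverse} of $\beta$ is $\beta^T(x,y)=\beta(y,x)$, and $\beta|Y$ denotes the restriction to $\Ev(Y)$. The \emph{orientation} $\beta[a,b,c]=\beta(a+b,a+c)$ of a triple changes under every transposition.

For fixed $c\in X$, the vectors $c+a$ form a basis of $\Ev(X)$. Thus $\beta$ is determined by its \emph{tournament at $c$}, which has vertex set $X\setminus c$ and an arc $a\to b$ when $\beta[c,a,b]=0$. Every tournament arises in this way. So $\Z$-rotations are the oriented two-graphs of~\cite{BC} in another form. Orientations of triples of edges were used to characterize planarity in~\cite{AS}.

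A cyclic order, cut open to a linear order, defines the $\Z$-rotation
\[
\beta(x,y)=|\{(a,b)\in x\times y: a<b\}|.
\]
Here $\beta[a,b,c]=o(a,b,c)$, and two disjoint pairs have value 1 exactly when they alternate. We identify the cyclic order with this form and call the form \emph{cyclic}.

A $\Z$-rotation is cyclic if and only if its tournament at $c$ is transitive. Otherwise the tournament has a directed triangle, whose union with $c$ we call a \emph{diamond}. The form has value 1 on each of the three partitions of a diamond into two pairs. For instance, $c+a$ and $b+f$ give $\beta[c,a,b]+\beta[c,a,f]=1$ when $a\to b\to f\to a$.

Disjoint sets $S,S'\subseteq X$ are \emph{orthogonal} if $\beta$ vanishes on $\Ev(S)\times\Ev(S')$. This relation is symmetric by~\eqref{eq:polar}. A \emph{module} is a set orthogonal to its complement. If $c\notin S$, then $S$ is a module exactly when, in the tournament at $c$, each vertex outside $S$ beats all of $S$ or is beaten by all of $S$.

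\subsection{The intersection form}

A \emph{system} $\beta$ on a graph $\Gamma$ consists of a $\Z$-rotation $\beta_v$ on each $E(v)$. The vertex $v$ is \emph{good} if $\beta_v$ is cyclic, and \emph{bad} otherwise. Bad vertices have degree at least 4. For $x,y$ in the cycle space $Z(\Gamma)$, put $x_v=x\cap E(v)$ and
\[
\ip xy_\beta=\sum_v\beta_v(x_v,y_v)+|x\cap y|.
\]
The next claim is standard; compare~\cite{CN}.

\begin{claim}\label{cl:form}
A rotation system $\omega$ is planar if and only if $\ip{\cdot}{\cdot}_\omega=0$. If a drawing on the sphere has rotation system $\omega$, then $\ip xy_\omega=\sum\mathrm{cr}(e,f)$, summed over $e\in x$, $f\in y$, $e\neq f$.
\end{claim}
\begin{proof}
Thicken $\Gamma$ to an oriented surface according to $\omega$, and push $y$ off $x$ along every edge. Modulo 2, the crossings in the disc of $v$ are counted by the pairs in which an end of $x$ precedes an end of $y$. Pairs on distinct edges give $\omega_v(x_v,y_v)$. An edge of $x\cap y$ gives one more pair at exactly one of its two ends. So we have the intersection form of the surface, which vanishes exactly when every component has genus zero.

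In a drawing on the sphere, $x$ and the pushed copy of $y$ cross evenly, and self-crossings of edges contribute in pairs. This gives the formula.
\end{proof}

Suppose that $\ip{\cdot}{\cdot}_\beta=0$. We will use two consequences.
\begin{enumerate}[(F1)]
\item If $x,y\in Z(\Gamma)$ have only the vertex $u$ in common, then $\beta_u(x_u,y_u)=0$.
\item If the edges of $Y\subseteq E(u)$ start internally disjoint $u$--$w$ paths, then the restriction of $\beta_w$ to the last edges of these paths is the reverse of $\beta_u|Y$.
\end{enumerate}
The first is immediate. For the second, extend $x,y\in\Ev(Y)$ along the paths. A shared path with $\ell$ edges contributes $\ell+(\ell-1)=1$. Hence $\beta_u(x,y)+\beta_w(x,y)=|x\cap y|$, and~\eqref{eq:polar} applies.

\subsection{From drawings to linear equations}\label{sec:lin}

Following~\cite{BFR}, a \emph{synchronized instance} $\I$ is a graph $\Gamma$ with disjoint pairs $\{u,u^*\}$ of \emph{matched} vertices, again called pipes. Each pipe has a bijection by which we identify the ends of edges at $u$ with those at $u^*$. It prescribes either $\beta_{u^*}=\beta_u$ or $\beta_{u^*}=\beta_u^T$. A \emph{solution} is a system satisfying these equations and $\ip{\cdot}{\cdot}_\beta=0$. An \emph{embedding} is a solution without bad vertices. The sites of $\I$ are its matched vertices.

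An atomic instance gives a synchronized one: collapse each hole of each atom to a new vertex, and match the two vertices coming from each pipe. Embeddings of the two instances correspond to each other, by Claim~\ref{cl:form} and by reopening the holes.

A \emph{solution} of a simultaneous instance is a system $\beta$ on $U$ such that $\ip{\cdot}{\cdot}_\beta$ vanishes on
\begin{equation}\label{eq:sim}
Z(G_1)\times Z(G_1),\qquad Z(G_2)\times Z(G_2),\qquad Z(G_0)\times Z(U).
\end{equation}

\begin{claim}\label{cl:draw}
Every $\Z$-embedding $\psi$ of an atomic or simultaneous instance gives a solution $\beta$ with the same orientations of triples at all sites. At an even vertex of $\psi$, the form $\beta_v$ is the rotation in $\psi$.
\end{claim}
\begin{proof}
Let $\omega$ be the rotation system, taken after collapsing the holes in the atomic case. At an original vertex $v$, let $k_v(e,f)$ be the parity of all crossings of $e$ and $f$ that are not disregarded. At both vertices coming from a pipe, let $k_v$ be the function $k$ of that pipe. Put
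\[
\beta_v(x,y)=\omega_v(x,y)+\sum_{e\in x,\ f\in y,\ e\ne f}k_v(e,f).
\]
This is a $\Z$-rotation with the required orientations, and the equations of the pipes hold. By Claim~\ref{cl:form}, it remains to check that, for distinct edges $e,f$ on one sphere, $\mathrm{cr}(e,f)$ is the sum of $k_v(e,f)$ over their common ends. In the simultaneous case,~\eqref{eq:sim} involves only pairs $e,f$ lying in one $G_i$, and for these it is clear.

In the atomic case, two edges that do not share a pipe visit at most one common atom, because $H$ is simple, and the equality is again clear. Two edges that share a pipe cross with parity $k(e,f)$ in an atom without a common end. If they have a common end $v$, then in its atom they cross with parity $k(e,f)+k_v(e,f)$.
\end{proof}

A spiral is \emph{algebraically forced} if in every solution all its triples have the same orientation. Such a spiral is forced, by Claim~\ref{cl:draw}. An instance together with a solution $\beta$ is \emph{realizable} if it has an embedding whose rotation is $\beta_v$ at every good vertex $v$.

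\section{Reductions}\label{sec:red}

Throughout this section, $\beta$ is a solution of a synchronized instance $\I$, and $u$ is a bad vertex whose degree $d$ is largest among the bad vertices. Put $X=E(u)$. If $u$ is matched, then $u^*$ is also bad. If $u$ is not matched, all instructions concerning $u^*$ are to be omitted. We call $u$ a \emph{cut vertex} if its edges lead to at least two components of $\Gamma-u$.

\begin{claim}\label{cl:menger}
Suppose that all edges of $X$ lead to one component $W$ of $\Gamma-u$, and let $D\subseteq X$ be a diamond. There is a bad vertex $w\in W$ with the following properties, where $K$ ranges over the components of $W-w$ and $S_K$ is the set of edges from $u$ to $K$.
\begin{enumerate}[(i)]
\item Each $S_K$ is a module in every solution, and $|S_K\cap D|\le1$.
\item If $|S_K|\le1$ for all $K$, then each $K$ has exactly one edge to $u$ and exactly one edge to $w$.
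\end{enumerate}
\end{claim}
In the situation of (ii) we call $u$ and $w$ \emph{antipodal}.
\begin{proof}
Let $D=\{a,b,c,f\}$. Two disjoint paths in $W$ from the ends of $a,b$ to the ends of $c,f$ would close up to two cycles meeting only at $u$. This contradicts (F1). By Menger's theorem, some vertex $w$ meets all paths in $W$ from the ends of $a,b$ to the ends of $c,f$.

Both $K$ and $W-K$ are connected. So even subsets of $S_K$ and of $X\setminus S_K$ extend to elements of $Z(\Gamma)$ meeting only at $u$, and $S_K$ is a module by (F1). It avoids $\{a,b\}$ or $\{c,f\}$, and a module cannot contain exactly two elements of a diamond. This proves (i). The edges of $D$ therefore start internally disjoint $u$--$w$ paths, and $w$ is bad by (F2).

In (ii), all $d$ edges of $X$ start internally disjoint $u$--$w$ paths. As $w$ is bad, its degree is at most $d$, so these paths use all edges at $w$. Every $K$ has an edge to $w$ and is visited by at most one of the paths. The assertion follows.
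\end{proof}

Each of the next three operations produces an instance $\I'$ with a solution $\beta'$ such that:
\begin{enumerate}[(R1)]
\item if $(\I',\beta')$ is realizable, then so is $(\I,\beta)$;
\item $\beta'$ has fewer bad vertices of degree $d$, and none of larger degree;
\item if a spiral is algebraically forced in $\I'$, then one is algebraically forced in $\I$.
\end{enumerate}
For the stretch, (R3) needs an additional assumption. Property (R2) will always be evident. The operations correspond to the stretch of~\cite{Ca,FT} and to SimplifyMatching and EncapsulateAndJoin of~\cite{BFR}.

\paragraph{Stretch.}
Let $S$ be a module of $\beta_u$ with $2\le|S|\le d-2$, and fix $a\in S$, $b\in X\setminus S$. Replace $u$ by vertices $u_1,u_2$ joined by a new edge $g$, giving the edges of $S$ to $u_1$ and the others to $u_2$. Put
\[
\beta'_{u_1}=\beta_u|(S\cup b),\qquad \beta'_{u_2}=\beta_u|((X\setminus S)\cup a),
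\]
with $b$ and $a$, respectively, renamed $g$. Do the same at $u^*$, and match $u_i$ with $u_i^*$ by a pipe of the same type as the old one.

Let $z=a+b$. Write $x,y\in\Ev(X)$ as $x=x'+x''+pz$ and $y=y'+y''+qz$, where $x',y'\in\Ev(S)$, $x'',y''\in\Ev(X\setminus S)$ and $p,q\in\Z$. A cycle with trace $x$ at $u$ corresponds to a new cycle that contains $g$ exactly when $p=1$. Its traces at $u_1$ and $u_2$ are represented by $x'+pz$ and $x''+pz$. Orthogonality and $\beta_u(z,z)=1$ give
\[
\beta_u(x'+pz,y'+qz)+\beta_u(x''+pz,y''+qz)+pq=\beta_u(x,y).
\]
Hence the intersection form is unchanged, and $\beta'$ is a solution.

Contracting the new edges turns an embedding of $\I'$ into one of $\I$ and affects no rotation outside $u,u^*$. This gives (R1). If $S$ is a module in every solution, then the construction applies to every solution. The forms at the new sites are restrictions of $\beta_u$ or $\beta_{u^*}$ to fixed sets, so (R3) holds under this assumption.

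\paragraph{Bypass.}
Let $u,w$ be antipodal, and identify $E(w)$ with $X$ along the $u$--$w$ paths. Every cycle has the same trace at $u$ and at $w$, and $\beta_w=\beta_u^T$ in every solution by (F2). By~\eqref{eq:polar}, replacing $(\beta_u,\beta_w)$ with $(\alpha,\alpha^T)$, for any $\Z$-rotation $\alpha$ on $X$, leaves the intersection form unchanged.

Delete the pipes at $u$ and $w$. If there were two of them, match $u^*$ with $w^*$ by the composed bijection and equation. Obtain $\beta'$ by the above replacement with some cyclic $\alpha$. Every solution of $\I$ solves $\I'$, so (R3) holds. If $u^*\ne w$, then in an embedding of $\I'$ we can change the cyclic order $\alpha$ so as to satisfy the deleted pipes, which gives (R1).

If $u^*=w$, the pipe defines a permutation $\pi$ of $X$. Its equation for $(\alpha,\alpha^T)$ takes the form
\begin{equation}\label{eq:pi}
\alpha[\pi a,\pi b,\pi c]=\alpha[a,b,c]+\varepsilon\qquad\text{for all distinct }a,b,c\in X,
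\end{equation}
for a fixed $\varepsilon\in\Z$. In every solution, $\beta_u$ satisfies~\eqref{eq:pi}. In this case we allow the bypass only if some cyclic order satisfies~\eqref{eq:pi}, and then (R1) holds as before. The next claim says when this happens; the condition on cycle lengths is familiar from~\cite{FT,BFR}.

\begin{claim}\label{cl:pi}
Some cyclic order satisfies~\eqref{eq:pi} if $\varepsilon=0$ and all cycles of $\pi$ have equal length, or if $\varepsilon=1$ and $\pi^2=\mathrm{id}$. In all other cases a spiral at $u$ is algebraically forced.
\end{claim}
\begin{proof}
Let $\varepsilon=0$. If the cycles have equal length and representatives $x_1,\dots,x_r$, use the order $x_1,\dots,x_r,\pi x_1,\dots,\pi x_r,\dots$. Otherwise some power $\tau$ of $\pi$ fixes an element $x$ and moves an element $y$. The triples $(x,\tau^{i+1}y,\tau^iy)$ form a spiral, and they have equal orientations by~\eqref{eq:pi}.

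Let $\varepsilon=1$. If $\pi^2=\mathrm{id}$, then $\pi$ has at most two fixed points $f,f'$, because $\beta_u$ satisfies~\eqref{eq:pi}. Use the order $f,x_1,\dots,x_r,f',\pi x_r,\dots,\pi x_1$, where the $x_i$ represent the 2-cycles and missing fixed points are omitted. Otherwise take $y$ with $\pi^2y\neq y$ and put $y_i=\pi^iy$. The orientations of the triples $(y_i,y_{i+1},y_{i+2})$ alternate. Hence the triples $(y_{i+1},y_{i+2},y_i)$ for even $i$ and $(y_i,y_{i+2},y_{i+1})$ for odd $i$ have equal orientations. They form a spiral.
\end{proof}

\paragraph{Join.}
Let $u$ and $u^*$ be cut vertices. Partition $X$ into classes $X_i$ according to the components of $\Gamma-u$, and into classes $Y_j$ according to those of $\Gamma-u^*$. By (F1), in every solution the classes of each partition are pairwise orthogonal for $\beta_u$.

Split $u$ into vertices $u_i$ with edge sets $X_i$, and $u^*$ into vertices $u^*_j$ with edge sets $Y_j$, restricting the forms. The classes are edge cuts, so the cycle space does not change. By orthogonality, neither does the intersection form. If $u$ is unmatched, this is the whole operation. Then (R3) is clear, and (R1) follows by concatenating the rotations at the vertices $u_i$.

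If $u$ is matched, add a disjoint bipartite graph $\Lambda$ with vertices $r_i,s_j$ and edge set $X$, in which the edges of $X_i\cap Y_j$ join $r_i$ to $s_j$. Put $\beta'_{r_i}=\beta_u|X_i$ and $\beta'_{s_j}=\beta_u^T|Y_j$. Match $r_i$ with $u_i$ and $s_j$ with $u_j^*$, by the equations that hold for these restrictions. For $x,y\in Z(\Lambda)$, orthogonality gives
\[
\ip xy_{\beta'}=\beta_u(x,y)+\beta_u^T(x,y)+|x\cap y|=0 .
\]
So $\beta'$ is a solution. The construction applies to every solution, and (R3) follows.

For (R1) we use the known fact~\cite{FK,BFR} that a connected plane bipartite graph has a disc that contains exactly one colour class and whose boundary crosses each edge once. To see it for a component of $\Lambda$, draw along each corner at each $s_j$ an arc joining the two neighbours of $s_j$ at that corner. The arcs form a connected plane graph on the vertices $r_i$, and a thin neighbourhood of a spanning tree is the disc.

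Given an embedding of $\I'$, read off the order of the edges along the boundary of each such disc. Concatenate these orders to a cyclic order $\omega$ on $X$. The classes of each partition are pairwise orthogonal for $\omega$. The rotation at $r_i$ is $\omega|X_i$, and the rotation at $s_j$ is $\omega^T|Y_j$. Give $u$ the rotation $\omega$, and give $u^*$ the rotation prescribed by its pipe. These restrict to the rotations at the vertices $u_i$ and $u_j^*$. By orthogonality the intersection form is still zero, so we have an embedding of $\I$.

\section{Proof of Theorem~\ref{thm:atomic}}\label{sec:atomic}

\begin{claim}\label{cl:sync}
If no spiral is algebraically forced in a synchronized instance $\I$, then $(\I,\beta)$ is realizable for every solution $\beta$.
\end{claim}
\begin{proof}
We use induction on the largest degree of a bad vertex, and then on the number of bad vertices of that degree. If there is no bad vertex, $\beta$ is an embedding. Otherwise choose $u$ as in Section~\ref{sec:red}. By (R1)--(R3), it suffices to find an applicable operation.

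If $u$ and $u^*$ are cut vertices, we join. Otherwise we may assume that $u$ is not a cut vertex, and we apply Claim~\ref{cl:menger}. If some $S_K$ has at least two elements, we stretch along it; it is a module in every solution and has at most $d-3$ elements. If none does, $u$ has an antipodal vertex, and the bypass is allowed by Claim~\ref{cl:pi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:atomic}]
Clearly (a) implies (b). At an even site the orientations are those of a cyclic order, so (b) implies (c). Under (c), no spiral is algebraically forced. Claim~\ref{cl:sync}, applied to the solution given by Claim~\ref{cl:draw}, yields (a) and the assertion about rotations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disc}]
Draw a copy $\tilde H$ of $H$ on the union of the atoms, with one vertex in each atom and one edge through each pipe. Cutting along $\tilde H$ turns atoms into discs and pipes into arcs. For suitable gluings and rotations of $\tilde H$, the result is the given thickening.

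Thus each $\Z$-embedding of $G$ in the thickening gives an atomic $\Z$-embedding of $G\sqcup\tilde H$ in which $\tilde H$ is uncrossed. The edges of $\tilde H$ are the auxiliary edges. If (c) holds in the thickening, it therefore holds for this atomic instance. Theorem~\ref{thm:atomic} gives an embedding that keeps the rotations at all even vertices, including those of $\tilde H$. Cut along $\tilde H$. The other implications are as before.
\end{proof}

\section{Instances with a spine}\label{sec:spine}

We now give a second condition under which the reductions never get stuck. It concerns a single solution.

\begin{definition}
A \emph{spine} of $(\I,\beta)$ is a forest $F\subseteq\Gamma$, together with a colouring of the edges outside $F$, such that the following hold.
\begin{enumerate}[(S1)]
\item Each component of $\Gamma$ contains at most one tree of $F$. At each vertex outside $F$, all edges have the same colour.
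\item Each bad vertex $v$ is incident to exactly one edge $c_v$ of $F$. For each colour, the restriction of $\beta_v$ to $c_v$ and the edges of that colour is cyclic.
\item Each pipe between bad vertices $v,v^*$ identifies $c_v$ with $c_{v^*}$ and preserves colours.
\end{enumerate}
\end{definition}

\begin{claim}\label{cl:spine}
If $(\I,\beta)$ has a spine, it is realizable.
\end{claim}
\begin{proof}
We use the induction of Claim~\ref{cl:sync}. By (R1) and (R2), it suffices to find operations after which there is still a spine. Let $c=c_u$, and let $T$ be the tree of $F$ containing $u$.

\paragraph{Case 1: $u$ and $u^*$ are cut vertices.}
We join. Since $T-u$ is connected, each class $X_i$ not containing $c$ leads to a component with no vertex of $F$. Such a class is monochromatic, and $\beta_u|X_i$ is cyclic. The same holds for the classes $Y_j$. Give the edges of $\Lambda$ their colours from $X$, and add its edge $c$ to $F$. A new vertex not incident to a copy of $c$ is good and monochromatic. The other new vertices inherit (S2) and (S3).

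\medskip
In the remaining cases we may assume that $u$ is not a cut vertex. Let $t$ be the tournament of $\beta_u$ at $c$.

\paragraph{Case 2: $t$ is not strongly connected.}
Partition $X\setminus c$ into nonempty sets $S_1,S_2$ with all arcs directed from $S_1$ to $S_2$. Both are modules. Stretch along each $S_i$ that has at least two elements, with $b=c$, and add the new edges to $F$. This replaces $u$ by a vertex of degree 3, which is good, and one or two leaves of $F$ carrying the forms $\beta_u|(S_i\cup c)$. The same happens at $u^*$. So we again have a spine. Contracting the new edges affects only $u$ and $u^*$, so (R1) and (R2) hold for the combined step.

\paragraph{Case 3: $t$ is strongly connected.}
Apply Claim~\ref{cl:menger} to a diamond containing $c$. The resulting vertex $w$ is bad, so it is a leaf of $T$. If $c=uw$, then $T$ is this single edge. Otherwise $T-u-w$ lies in one component $K_0$ of $W-w$, and $c\in S_{K_0}$. We claim that then $S_{K_0}=\{c\}$.

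Suppose not. The set $M=X\setminus S_{K_0}$ is a nonempty module. So each element of $S_{K_0}\setminus c$ beats all of $M$ or is beaten by all of $M$. Since $t$ is strongly connected, there is an arc $s\to s'$ where $s$ is beaten by $M$ and $s'$ beats $M$. For any $a\in M$, the set $\{c,a,s,s'\}$ is a diamond. Claim~\ref{cl:menger} gives a bad vertex $w'$ such that no two of these four edges lead to the same component of $W-w'$.

We have $w'\ne w$, because $c,s\in S_{K_0}$. Being a leaf of $T$, the vertex $w'$ lies in $K_0$. The end of $a$ is joined to $w$ by a path in $W-K_0$. The vertex $w$ is joined to the end of $c$ by a path in $T-u$, which avoids the leaf $w'$. So $a$ and $c$ lead to the same component of $W-w'$, a contradiction.

Every component $K$ of $W-w$ other than $K_0$ is disjoint from $F$, so all edges incident to $K$ have one colour. Suppose that $|S_K|\ge2$ for such a $K$. Stretch along $S_K$ with $b=c$, and give the new edges this colour. Then $u_1$ is good and monochromatic, and $u_2$ inherits (S2). The same holds at $u^*$, and we have a spine.

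If there is no such $K$, then $u$ and $w$ are antipodal, and the bijection $E(u)\to E(w)$ sends $c$ to $c_w$ and preserves colours. So the bypass preserves (S1)--(S3). It remains to see that it is allowed when $u^*=w$. In that case $\pi$ fixes $c$ and preserves colours. By (S2), $t$ is a linear order on each colour, and by~\eqref{eq:pi}, $\pi$ preserves this order if $\varepsilon=0$ and reverses it if $\varepsilon=1$. Hence $\pi=\mathrm{id}$ or $\pi^2=\mathrm{id}$, respectively, and Claim~\ref{cl:pi} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:sim}}\label{sec:sim}

We delete isolated vertices of $U$. The \emph{rank} of a simultaneous instance is $\dim Z(G_0)$. The \emph{bridges} of a subgraph $A\subseteq U$ are the classes of the equivalence relation on $E(U)\setminus E(A)$ generated by sharing a vertex outside $A$. They are taken in the union graph, as in~\cite{BKR}.

\subsection{Rank zero}

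Let $\Gamma_i$ arise from $U$ by replacing each edge outside $G_i$ with two pendant edges, one at each of its ends. Let $\I(U)$ be the synchronized instance on $\Gamma_1\sqcup\Gamma_2$ in which the two copies of each vertex of $U$ are matched and must carry equal forms.

\begin{claim}\label{cl:forest}
If $U$ has rank zero, then $U$ and $\I(U)$ have the same solutions. If $(\I(U),\beta)$ is realizable, then so is $(U,\beta)$.
\end{claim}
\begin{proof}
We have $Z(\Gamma_i)=Z(G_i)$, and the third condition in~\eqref{eq:sim} is vacuous. This proves the first assertion.

The forest $G_0$, together with short initial pieces of all other edges, is a forest $G_0^+$ contained in both $\Gamma_1$ and $\Gamma_2$. An embedding of $\I(U)$ embeds $G_0^+$ twice on the sphere with the same rotations. After an orientation preserving homeomorphism, the two copies coincide. Draw each $G_i$ as it is drawn in $\Gamma_i$, and perturb into general position.
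\end{proof}

\subsection{Cycle reduction}

The following operation is an algebraic version of the cycle reduction in~\cite{FKMP,FK}. Let $C=v_1\dots v_m$ be a common cycle, and put $p_i=v_{i-1}v_i$ and $n_i=v_iv_{i+1}$. Given a solution $\beta$, the \emph{side} at $v_i$ of an edge $e\in E(v_i)\setminus E(C)$ is $\beta_{v_i}[n_i,e,p_i]$. In an actual rotation, side 0 is to the left of $C$.

For a set $\B$ of bridges of $C$, let $U[\B]$ consist of these bridges, the vertices of $C$, a new vertex $h$, and new common edges $hv_1,\dots,hv_m$. We call $h$ the \emph{hub} and its edges \emph{spokes}. The rank of $U[\B]$ is one less than that of the union of $C$ and $\B$. In particular, it is less than the rank of $U$.

\begin{claim}\label{cl:cycle}
Let $\beta$ be a solution of $U$.
\begin{enumerate}[(i)]
\item All attachments of a bridge to $C$ have the same side. A bridge without attachments is assigned side 0.
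\item Suppose that all bridges in $\B$ have side $s$. Then $U[\B]$ has the following solution $\beta[\B]$. At $v_i$, restrict $\beta_{v_i}$ to $n_i$ and the edges of $\B$, and rename $n_i$ as the spoke; using $p_i$ gives the same form. At $h$, take the order $hv_1,\dots,hv_m$ if $s=1$, and its reverse if $s=0$. Elsewhere keep $\beta$.
\item Let $(U^s,\beta^s)$ be the pair obtained from all bridges of side $s$. Suppose that for both $s$ some embedding of $U^s$ agrees with $\beta^s$ at the hub and at all vertices that are good for $\beta$. Then $(U,\beta)$ is realizable.
\end{enumerate}
\end{claim}
\begin{proof}
At $v_i$, omit the indices and put $z=n+p$. If $e$ has side $s$, then
\begin{equation}\label{eq:side}
\beta(n+e,z)=s,\qquad \beta(z,n+e)=s+1,\qquad\beta(z,z)=1 .
\end{equation}

(i) Consider attachments $e$ at $v_i$ and $f$ at $v_j$, with sides $s$ and $s'$, joined by a path through their bridge. If $i=j$, this path is a cycle $y$, and $\ip Cy_\beta=\beta(z,e+f)=s+s'$. Otherwise close it up to a cycle $y$ by the arc $v_iv_{i+1}\dots v_j$. The contributions to $\ip Cy_\beta$ are $s+1$ at $v_i$, then $\beta(z,p+f)=s'$ at $v_j$, and 1 from the edges and inner vertices of the arc. In both cases $s+s'=\ip Cy_\beta=0$ by~\eqref{eq:sim}.

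(ii) For $e,f$ of side $s$, expanding $\beta(n+e+z,n+f+z)$ by~\eqref{eq:side} gives $\beta[p,e,f]=\beta[n,e,f]$. So $p$ and $n$ give the same form.

Let $\bar x\in Z(U[\B])$, let $x_i\in\Z$ indicate whether $\bar x$ contains $hv_i$, and put $\xi_i=x_1+\dots+x_i$. Then $\xi_0=\xi_m=0$. Replace the spokes of $\bar x$ by $\sum_i\xi_in_i$ to obtain $x\in Z(U)$. If $\bar x$ lies in $G_0$, $G_1$ or $G_2$ of the new instance, then $x$ lies in the corresponding graph of $U$. Define $y_i,\eta_i,y$ from $\bar y$ in the same way. It suffices to prove that $\ip xy_\beta=\ip{\bar x}{\bar y}_{\beta[\B]}$.

At $v_i$ we have $x_{v_i}=\hat x+\xi_{i-1}z$, where $\hat x$ is the trace of $\bar x$ with the spoke renamed $n$. The set $\hat x$ is a sum of terms $n+e$, and their number has parity $x_i$. So~\eqref{eq:side} gives
\[
\beta(x_{v_i},y_{v_i})=\beta(\hat x,\hat y)+s\,x_i\eta_{i-1}+(s+1)\,\xi_{i-1}y_i+\xi_{i-1}\eta_{i-1}.
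\]
Summed over $i$, the last terms cancel the contribution $\sum_i\xi_i\eta_i$ of the edges of $C$. The two middle terms sum to $\sum_{j<i}x_jy_i$ if $s=0$, and to $\sum_{j<i}y_jx_i$ if $s=1$. By~\eqref{eq:polar}, this is exactly the contribution of the hub and the spokes to $\ip{\bar x}{\bar y}_{\beta[\B]}$. All other contributions agree.

(iii) Spokes are common, so no edge crosses them. In each of the two embeddings, take a thin disc around the star of spokes with $v_1,\dots,v_m$ on its boundary. Remove its interior and draw $C$ along the boundary. By the rotations at the hubs, the rest of $U^0$ lies to the left of $C$ and the rest of $U^1$ to the right. Glue the two remaining discs along $C$.

If $v_i$ is good, then $\beta_{v_i}$ lists $n_i$, the edges of side 0, then $p_i$, and the edges of side 1. The order within side $s$ is determined by $\beta^s_{v_i}$. So the rotation at $v_i$ is $\beta_{v_i}$.
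\end{proof}

\subsection{Combining the bridges}

A \emph{spine} of $(U,\beta)$ is a common tree $T$ with at least one edge that has the following property. Every bad vertex $v$ is a leaf of $T$, with edge $c_v$, and for each bridge $B$ of $T$ the restriction of $\beta_v$ to $c_v$ and the edges of $B$ is cyclic.

\begin{claim}\label{cl:simspine}
If $(U,\beta)$ has a spine, it is realizable.
\end{claim}
\begin{proof}
We use induction on the rank. In rank zero, the two copies of $T$ form a spine of $(\I(U),\beta)$, with the bridges of $T$ as colours. Claims~\ref{cl:spine} and~\ref{cl:forest} apply.

Otherwise extend $T$ to a maximal forest of $G_0$ and let $C$ be a fundamental cycle. Then $C\cap T$ is empty or a path, possibly a single vertex. We verify the hypothesis of Claim~\ref{cl:cycle}(iii). Note that a vertex that is bad for $\beta^s$ is bad for $\beta$.

\paragraph{Case 1: $C\cap T$ contains an edge or is a single good vertex.}
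Let $T^s$ consist of the spokes and those edges of $T$ that lie in $U^s$. This is a tree, because each branch of $T$ hanging from $C\cap T$ lies in one bridge of $C$. It contains all vertices of $T$ that occur in $U^s$, so each bridge of $T^s$ is contained in a bridge of $T$. If $v\in C$ is bad, then $c_v$ is an edge of $C$, and by Claim~\ref{cl:cycle}(ii) the spoke at $v$ takes its role. Hence $T^s$ is a spine of $(U^s,\beta^s)$ for both $s$, and induction applies.

\paragraph{Case 2: $C\cap T$ is empty or is a single bad vertex $v$.}
Now $C$ lies in one bridge $B$ of $T$, and $T$ lies in one bridge of $C$, say of side $s$. Count the spokes as edges of $B$. Then each bridge of $T$ in $U^s$ is contained in an old bridge of $T$, and the spoke at $v$ represents an edge of $B$. So $T$ is a spine of $(U^s,\beta^s)$, and induction applies.

Consider the other instance $U^{1-s}$. If $C\cap T$ is empty, it has no bad vertex, and any spoke is a spine. Otherwise only $v$ can be bad. Add $c_v$ to $U^{1-s}$ as a pendant common edge, and use at $v$ the restriction of $\beta_v$ to the enlarged set of edges. This is still a solution, since $c_v$ lies on no cycle. Each bridge of $c_v$ is again contained in an old bridge of $T$, so $c_v$ is a spine. Apply induction and delete $c_v$. As $v$ is bad for $\beta$, its rotation need not be preserved.
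\end{proof}

\begin{claim}\label{cl:sim}
If no spiral is algebraically forced in a simultaneous instance $U$, then $(U,\beta)$ is realizable for every solution $\beta$.
\end{claim}
\begin{proof}
We use induction on the rank. Rank zero follows from Claims~\ref{cl:sync} and~\ref{cl:forest}. Otherwise let $C$ be a common cycle.

\paragraph{Step 1: single bridges.}
Let $B$ be a bridge of $C$. The instance $U_B=U[\{B\}]$ does not depend on a solution. By Claim~\ref{cl:cycle}, \emph{every} solution of $U$ gives a solution of $U_B$, whichever side it assigns to $B$. The hub is good in these solutions, so no spiral is algebraically forced there. At any other vertex they are restrictions to a fixed set of edges, so an algebraically forced spiral would also be one in $U$. By induction, $(U_B,\beta[\{B\}])$ is realizable. Let $\gamma^B$ be the rotation system of an embedding that realizes it. By Claim~\ref{cl:form}, it is a solution of $U_B$.

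\paragraph{Step 2: one side.}
Fix $s$, and let $T$ be the star of spokes in $U^s$. Its bridges are the bridges $B$ of $C$ of side $s$, and all their systems $\gamma^B$ agree with $\beta^s$ at the hub. Define a system $\delta$ on $U^s$ as follows.
\begin{itemize}
\item At the hub, use $\beta^s$.
\item At a vertex of $B$ outside $T$, use $\gamma^B$.
\item At $v_i$, specify the tournament at the spoke. For two edges of the same bridge $B$, take the arc from $\gamma^B$. For edges of different bridges, take it from $\beta^s$.
\end{itemize}

We check that $\delta$ is a solution. Since $T$ is a common tree, each of the four cycle spaces in~\eqref{eq:sim} is spanned by elements contained in subgraphs $T\cup B$. Let $x\subseteq T\cup B$ and $y\subseteq T\cup B'$ be such elements, forming a pair covered by~\eqref{eq:sim}.

If $B=B'$, then $\ip xy_\delta=\ip xy_{\gamma^B}=0$. If $B\neq B'$, then $x$ and $y$ meet only in $T$. At $v_i$, with spoke $c$, their traces are sums of vectors $c+e$ with $e\in B$ and $c+f$ with $f\in B'$, respectively. On such pairs $\delta$ equals $\beta^s$. Thus $\ip xy_\delta=\ip xy_{\beta^s}=0$.

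The restriction of $\delta$ to each $T\cup B$ is $\gamma^B$. Hence $T$ is a spine of $(U^s,\delta)$, and this pair is realizable by Claim~\ref{cl:simspine}.

\paragraph{Step 3: both sides.}
At a vertex that is good for $\beta$, each $\gamma^B$ agrees with the corresponding restriction of $\beta$. So $\delta$ equals $\beta^s$ there, as it does at the hub. The embeddings from Step 2 therefore satisfy the hypothesis of Claim~\ref{cl:cycle}(iii).
\end{proof}

Theorem~\ref{thm:sim} now follows exactly as Theorem~\ref{thm:atomic} did, with Claim~\ref{cl:sim} in place of Claim~\ref{cl:sync}.

\section{Tractability}\label{sec:alg}

We prove Theorem~\ref{thm:alg}. An embedding gives a solution without bad vertices. Together with Claims~\ref{cl:sync} and~\ref{cl:sim}, this shows that an instance has an embedding if and only if it has a solution and no algebraically forced spiral.

\paragraph{Algorithm.}
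At each vertex fix an edge $c$, and take the arcs of the tournament at $c$ as unknowns. There are $O(n^2)$ unknowns, and each value $\beta_v(x,y)$ is an affine function of them. By bilinearity, the conditions on the intersection form need only be imposed on bases of the cycle spaces. Including the pipes, this gives $O(n^2)$ linear equations. Solve them by Gaussian elimination in $O(n^6)$ time, and reject if there is no solution.

Otherwise express the orientation of each of the $O(n^3)$ ordered triples as an affine function of the $O(n^2)$ free parameters. At each site, group the triples that have identical functions; this takes $O(n^5)$ time. For each group, form a digraph on ordered pairs of edges, with arcs $(a,c)\to(a,b)$ and $(a,c)\to(b,c)$ for every triple $(a,b,c)$ of the group. Algebraically forced spirals correspond to closed walks in these digraphs. Accept if and only if all of them are acyclic.

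\paragraph{Finding an embedding.}
Compute one solution and follow the proofs, each step of which takes polynomial time. To bound the number of operations in Claims~\ref{cl:sync} and~\ref{cl:spine}, we use a potential like that of~\cite{BFR}. A bad unmatched vertex of degree $d$, or a pipe between bad vertices of degree $d$, has weight $d-3$. The exception is a pipe between two cut vertices, which has weight $2d-7$. No operation changes which of the remaining old vertices are cut vertices.

We stretch only vertices that are not cut vertices, and their two parts are not cut vertices either. So a stretch replaces weight $d-3$ by at most $d-4$. Splitting a cut vertex creates vertices that are not cut vertices, of total weight at most $d-4$. So a join replaces $2d-7$ by at most $2d-8$, or $d-3$ by at most $d-4$. A bypass replaces $2(d-3)$ by at most $2d-7$, or removes a pipe $\{u,w\}$ altogether. Thus there are $O(n)$ operations, each adding $O(n)$ edges.

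In the recursions of Claims~\ref{cl:simspine} and~\ref{cl:sim}, an instance of rank $r$ is replaced by $O(n)$ instances with no more edges, whose ranks sum to $r-1$. Each recursion therefore has at most $r$ nodes of positive rank. The total time is polynomial. \qed

\end{document}
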